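\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\title{A universal H\"older exponent for the gradient of scalar $p$-harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begingroup
\renewcommand{\thefootnote}{}
\footnotetext{\emph{Mathematics Subject Classification (2020):} 35J92, 35B65, 35B53, 35J70.}
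\endgroup

\begin{abstract}
We prove that there is an absolute constant $\alpha>0$ such that scalar $p$-harmonic functions are locally $C^{1,\alpha}$ for every $p>2$ and in every dimension $n$. For $p\geq n+2$ the constant in the estimate is absolute as well. Earlier exponents either decay like $1/p$ or depend on $n$. As a consequence, the field $|Du|^{(s-2)/2}Du$ is locally Lipschitz for all $s$ above an absolute threshold, whereas the threshold $(p-1)(n-2)/(n-1)$ in the weighted Hessian estimates grows linearly in $p$. The proof replaces balls by neighborhoods built from the heat semigroup, and improves flatness through a strict decay estimate for a barycentric defect of convexity. It uses no compactness of families of solutions.
\par\medskip\noindent\textbf{Keywords.} $p$-Laplacian, gradient H\"older exponent, dimension-free estimate, weighted Hessian, Liouville theorem.
\end{abstract}

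\section{Introduction}

Fix $p>2$ and an open subset $\Omega$ of $\R^n$, $n\geq2$. A real-valued function $u\in W^{1,p}_{\rm loc}(\Omega)$ is $p$-harmonic if
\begin{equation}\label{eq:plap}
 \diver\bigl(|Du|^{p-2}Du\bigr)=0
\end{equation}
in the weak sense. We use the notation
\[
 \varepsilon=\frac1{p-2},\qquad Q=|Du|,\qquad N_s=Q^{(s-2)/2}Du\quad(s>0),
\]
with $N_s=0$ on the critical set $\{Q=0\}$.

By the classical theory \cite{Ural,DiB,Lewis,Tolksdorf}, $Du$ is locally H\"older continuous with an exponent depending on $n$ and $p$. In the plane, Iwaniec and Manfredi \cite{IM} found the optimal exponent,
\[
 \frac{p+\sqrt{p^2+12p-12}}{6(p-1)},
\]
which decreases to $1/3$ as $p\to\infty$. It is natural to ask whether adding variables can destroy this uniform lower bound.

Two kinds of results are available for $n\geq3$. The first gives exponents of order $1/p$. The recent computer-assisted solution of the $C^{p'}$ conjecture gives an exponent slightly larger than $1/(p-1)$ in all dimensions; see \cite{Cp} and the account by Lee \cite[Section 1]{Lee}, who also gives a proof by hand for $n\leq4$. Behn, Diening and Nowak \cite{BDN} treat explicit ranges of $p$ in low dimensions, and Ma, Wang and Zhu \cite{MWZ} obtain $B/(p-1)$ for $p\geq p_0(n,B)$. The second kind is uniform in $p$ but depends on the dimension. Building on the $C^{1,\alpha_n}$ estimate for infinity-harmonic functions in \cite{OpenAI}, Nystr\"om \cite[Theorem 1.1]{Nys} obtained an exponent $\alpha(n)>0$ valid for all $p\geq2$. It comes from compactness in $\R^n$, with no lower bound as $n\to\infty$. These results leave open the possibility that the optimal exponent tends to zero when $n$ and $p$ grow together. We show that it does not.

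\begin{theorem}[Universal gradient exponent]\label{thm:main}
There are absolute constants $\alpha\in(0,1)$ and $C$ with the following property. If $n\geq2$, $p>2$, $u$ is $p$-harmonic in $\Omega\subset\R^n$ and $B_{2r}\Subset\Omega$, then
\begin{equation}\label{eq:main}
 |Du(x)-Du(x')|\leq C\Bigl(1+\frac n{p-2}\Bigr)^{\alpha/2}
 \Bigl(\frac{|x-x'|}r\Bigr)^\alpha\sup_{B_{2r}}Q
 \qquad(x,x'\in B_r).
\end{equation}
\end{theorem}

Our starting point was weighted second-order regularity. Dong, Peng, Zhang and Zhou \cite[Theorem 1.1]{DFZZ} and Sarsa \cite[Theorem 1.1]{Sarsa} proved that $N_s\in W^{1,2}_{\rm loc}$ when $s>m=(p-1)(n-2)/(n-1)$. Kim \cite[Theorem 1.1]{Kim} lowered this to $s\geq m-\sigma(n,p)$ for $n\geq3$, with an explicit gain $0<\sigma(n,p)\leq m/4$. These thresholds are proportional to $p$. Theorem~\ref{thm:main} gives an absolute threshold, and a pointwise bound above it.

\begin{theorem}[Weighted estimate with an absolute threshold]\label{thm:weighted}
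Let $\alpha$, $u$ and $B_{2r}$ be as in Theorem~\ref{thm:main}, and let $s\geq2/\alpha$. Then $N_s$ is locally Lipschitz in $\Omega$, and
\begin{equation}\label{eq:weighted}
 \sup_{B_r\cap\{Q>0\}}Q^{s-2}|D^2u|^2\leq C(n,p)\,r^{-2}\sup_{B_{2r}}Q^s .
\end{equation}
If $k\geq1$ is an integer and $s>2k/\alpha$, then $N_s\in C^k(\Omega)$.
\end{theorem}

In particular, for $p>2k/\alpha$ the natural gradient $N_p$ and the stress $N_{2(p-1)}$ are of class $C^k$ in every dimension. For $k=1$ this gives the $C^1$ regularity of $N_p$ conjectured in \cite[Conjecture 2.28]{BDW}, in the scalar case and for all $p$ above an absolute constant. A Liouville theorem with a universal growth exponent is stated in Corollary~\ref{cor:liouville}.

We describe the proof. In normalized form, \eqref{eq:plap} is the sum of the infinity Laplacian and $\varepsilon\Delta$. The second term is not small when $n$ is comparable to $p$ or larger, because a radial cutoff contributes an error of size $\varepsilon n$. We therefore localize with cutoffs whose Laplacian is controlled by definition. They depend on the solution, and we rebuild them at each scale with the heat semigroup. Section~\ref{sec:alt} proves an alternative in this setting: either $u$ becomes flatter, or the upper bound for $Q$ drops by an amount proportional to the flatness.

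It remains to prevent the upper bound from dropping at every scale. In Section~\ref{sec:thin} we measure the failure of semiconvexity in the directions transverse to the gradient by a defect $\cD(T)$, where $1/T$ is the semiconvexity constant. A maximum principle gives $\cD(T)\leq CT$. If this were sharp, the alternative would force $Q$ to be low wherever the defect is nearly extremal for small $T$. Two further maximum principles show that this is incompatible with near extremality for larger $T$. Hence $\cD(T)=o(T)$, and flatness improves. In these maximum principles all points move together under the Laplacian, so the dimension does not enter.

Several ingredients are borrowed. The anisotropic rescaling is that of Evans and Savin \cite{ESavin}, also used in \cite{OpenAI,Nys}. As described in \cite[Section 1.4]{Nys}, the Liouville theorem of \cite{OpenAI} is proved with quadratic and barycentric envelopes, and this suggested the envelope used here. The behavior of supersolutions under convex envelopes goes back to Alvarez, Lasry and Lions \cite{ALL}. That a nearly extremal chord forces flatness is an idea of Crandall and Evans \cite{CE}. The squared term in Lemma~\ref{lem:shift} is modeled on the flatness estimate of Evans and Smart \cite{ESmart}, and the doubling of variables follows Ishii and Lions \cite{IL}. We use none of the theorems in \cite{BDN,Cp,Lee,MWZ,Nys,OpenAI}.

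\section{Preliminaries and the basic alternative}\label{sec:alt}

\subsection{Notation, cutoffs and frames}

Until Subsection~\ref{sec:weighted}, $c$ and $C$ denote positive absolute constants, and $s$ is a real variable unrelated to the weight. For a symmetric matrix $X$ we write $X[\zeta]=\zeta\cdot X\zeta$.

We use the following classical facts \cite{DiB,Lewis,Tolksdorf}. The function $u$ is $C^1$, it is smooth on $\{Q>0\}$, and there
\begin{equation}\label{eq:norm}
 \varepsilon\Delta u+D^2u[\nu]=0,\qquad \nu=Du/Q.
\end{equation}
Locally, $u$ is the uniform limit as $\kappa\downarrow0$ of smooth solutions of $\diver((\kappa+|Du|^2)^{(p-2)/2}Du)=0$. Consequently, if a $C^2$ function $\varphi$ touches $u$ from above at $x$, then
\begin{equation}\label{eq:visc}
 \varepsilon\Delta\varphi(x)+D^2\varphi(x)[\nu]\geq0
\end{equation}
for some $|\nu|\leq1$, where $\nu=\nu(x)$ if $Q(x)>0$. The same holds for $-u$.

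Let $e$ be a unit vector and $\phi(x)=u(x)-e\cdot x$. For $t>0$ and any $y\in\R^n$ we have $|te+y|\leq t+e\cdot y+|y|^2/(2t)$. Hence, if $Q\leq1$ on the relevant segment,
\begin{equation}\label{eq:chord}
 \phi(x+te+y)-\phi(x)\leq\frac{|y|^2}{2t}.
\end{equation}
For $0<\lambda\leq1$ put
\[
 |\zeta|_{e,\lambda}^2=(\zeta\cdot e)^2+\lambda^{-2}|\zeta-(\zeta\cdot e)e|^2 .
\]
If $N\geq1$, $|e'-e|\leq N\lambda$ and $\mu\leq N\lambda$, then
\begin{equation}\label{eq:norms}
 |\zeta|_{e,\lambda}\leq3N|\zeta|_{e',\mu}.
\end{equation}

A \emph{cutoff of shape $(e,\lambda,R)$ at $x_0$} is a function $\psi\in C^\infty(\R^n)$ with $\psi(x_0)\leq0$ and
\begin{equation}\label{eq:cutoff}
 |D\psi\cdot\zeta|\leq\frac{|\zeta|_{e,\lambda}}R,\qquad
 D^2\psi[\zeta]\leq\frac{|\zeta|^2_{e,\lambda}}{R^2},\qquad
 \varepsilon|D\psi|^2\leq\frac1{R^2},\qquad
 \varepsilon\Delta\psi\leq\frac1{R^2}.
\end{equation}
A \emph{frame at $x_0$} is a quadruple $\cF=(q,\lambda,R,\psi)$ with the following properties. The vector $q$ is nonzero, $e=q/|q|$, and $\psi$ is a cutoff of shape $(e,\lambda,R)$ at $x_0$. The \emph{region} $U=\{\psi\leq1\}$ is a compact subset of $\Omega$. Finally, $Q\leq|q|$ on $U$, and
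\begin{equation}\label{eq:flat}
 |u(x')-u(x)-q\cdot(x'-x)|\leq2|q|\lambda^2R
 \quad\text{if }[x,x']\subset U,\ |x'-x|_{e,\lambda}\leq R .
\end{equation}
We call $\lambda$ the \emph{aperture}. The region contains $\{|x-x_0|_{e,\lambda}\leq R\}$. When $\lambda=1$, \eqref{eq:flat} follows from $Q\leq|q|$.

For $0<\vartheta\leq1$, a frame is \emph{$\vartheta$-wide} if its cutoff even has shape $(e,\lambda,R/\vartheta)$. The following operations are immediate from the definitions. If $\lambda\leq\vartheta\leq1$, then
\begin{equation}\label{eq:shorten}
 (q,\lambda/\vartheta,\vartheta^2R,\psi)
\end{equation}
is a $\vartheta$-wide frame at $x_0$; we call this \emph{shortening}. If also $\psi(x)\leq\sigma\leq1-\vartheta$, replacing $\psi$ by $(\psi-\sigma)/\vartheta$ in \eqref{eq:shorten} gives a frame at $x$ with region $\{\psi\leq\sigma+\vartheta\}$; we call this \emph{recentering}.

\begin{lemma}[Construction of cutoffs]\label{lem:cutoff}
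Let $f:\R^n\to[0,1]$ be Lipschitz, with $f(x_0)\leq1/2$, $\varepsilon|Df|^2\leq r^{-2}$, and $\varepsilon\Delta f\leq r^{-2}$ in distributions. For any $e$ and $\lambda$ there is a cutoff $\psi$ of shape $(e,\lambda,r/6)$ at $x_0$ such that every point of $\{\psi\leq1\}$ is within $|\cdot|_{e,\lambda}$-distance $r$ of a point of $\{f<1\}$.
\end{lemma}

\begin{proof}
Let $g(x)=\min_\zeta\{f(x+\zeta)+r^{-2}|\zeta|_{e,\lambda}^2\}$. As a continuous infimum of translates of $f$ plus constants, $g$ inherits the bounds on $Df$ and $\Delta f$. In the norm $|\cdot|_{e,\lambda}$ it is $2/r$-Lipschitz and $2/r^2$-semiconcave. Take a mollification $\tilde g$ with $|\tilde g-g|\leq1/20$ and put $\psi=3(\tilde g-11/20)$. Then $\psi(x_0)\leq0$, and $\psi\leq1$ implies $g<1$.
\end{proof}

Let $B_s$ be standard Brownian motion in $\R^n$ and $P_sg(x)=\E\,g(x+\sqrt{2\varepsilon}B_s)$. For $\tau>0$ define the averaging operator
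\[
 \cR g=\int_0^\infty k(s)P_{s\tau}g\,ds,\qquad k(s)=\tfrac12s^2e^{-s}.
\]
For bounded Borel $g$ with values in $\R$ or $\R^n$, and with the Hilbert--Schmidt norm on matrices,
\begin{equation}\label{eq:R1}
 \tau\varepsilon|\Delta\cR g|\leq C\|g\|_\infty,\qquad
 \tau\varepsilon|D\cR g|^2\leq C\|g\|_\infty^2 .
\end{equation}
For scalar $g\geq0$ we also have
\begin{equation}\label{eq:R2}
 \tau\varepsilon\Delta\cR g\leq\cR g,\qquad
 \tau\varepsilon|D\cR g|^2\leq C\|g\|_\infty^{1/2}(\cR g)^{3/2}.
\end{equation}
Indeed, $\tau\varepsilon\Delta\cR g=-\int k'(s)P_{s\tau}g\,ds$ and $-k'\leq k$. For the gradient bounds, write $\sqrt{2\varepsilon s}\,\partial_iP_sg(x)=\E[\gamma_i\,g(x+\sqrt{2\varepsilon s}\,\gamma)]$ with $\gamma$ a standard Gaussian vector. Bessel's inequality for the orthonormal system $(\gamma_i)$ gives the bound in \eqref{eq:R1}. H\"older's inequality with exponents $4$ and $4/3$, applied first to one directional derivative and then in $s$, gives the bound in \eqref{eq:R2}.

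\subsection{Persistence of a nearly maximal gradient}

\begin{lemma}[Persistence]\label{lem:persist}
For $\delta\in(0,1]$ and $s_1\in(0,1/8]$ there is $\eta=\eta(\delta,s_1)\in(0,1/2)$ with the following property. Suppose that $Q(x)\geq1-\eta\mu^2$, where $0<\mu\leq1$, and put $\nu_0=\nu(x)$. Let $\psi$ be a cutoff of shape $(\nu_0,\mu,r)$ at $x$ such that $\{\psi\leq1\}$ is a compact subset of $\Omega$ on which $Q\leq1$. Let $Z_s=x+\sqrt{2\varepsilon}B_s$ and $s_1\leq s/r^2\leq1/8$. Then, with probability at least $1-\delta-e^{-r^2/(32s)}$,
\[
 \psi(Z_s)<\frac12\qquad\text{and}\qquad
 u\Bigl(Z_s+\frac r{32}\nu_0\Bigr)-u\Bigl(Z_s-\frac r{32}\nu_0\Bigr)\geq\frac r{16}-\delta\mu^2r .
\]
\end{lemma}

\begin{proof}
By scaling, take $r=1$. For $a\geq1$ we have $\varepsilon\Delta e^{a\psi}\leq2a^2e^{a\psi}$. Optional stopping with $a=1/(8s)$ shows that $\psi(Z)$ reaches $1/2$ by time $s$ with probability at most $e^{-1/(32s)}$.

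On $\{Q>0\}$ put $g=Q^{-1}(I-\nu\otimes\nu)D^2u\,\nu$ and $L\varphi=\varepsilon\Delta\varphi+D^2\varphi[\nu]+2g\cdot D\varphi$. Equation \eqref{eq:norm} and its derivatives give
\[
 Lu=0,\qquad L(Du)=0,\qquad LQ^2\geq2Q^2|g|^2 .
\]
Let $b$ be a real Brownian motion with $d\langle b\rangle=2\,ds$, independent of $B$. Solve
\[
 dX^\pm=dZ\pm\nu(X^\pm)\,db+2g(X^\pm)\,ds,\qquad X_0^\pm=x .
\]
Both processes have generator $L$. Put $Y^\pm=X^\pm-Z\mp b\nu_0$ and $f=1-Du\cdot\nu_0\geq0$. Let $\mathfrak t$ be the minimum of $s$ and the first time at which one of the equalities
\begin{equation}\label{eq:stop}
 \psi(Z)=\tfrac12,\qquad |b|=\tfrac18,\qquad |Y^\pm|=\tfrac\mu8,\qquad f(X^\pm)=\tfrac{\mu^2}2
\end{equation}
holds. Up to time $\mathfrak t$, the $|\cdot|_{\nu_0,\mu}$-ball of radius $1/2$ about $Z$ lies in $\{\psi\leq1\}$ and contains $X^\pm$, and $Q(X^\pm)\geq1/2$. Thus the processes are well defined, and all stopped local martingales below are martingales.

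The process $f(X^\pm)$ is a martingale starting from a value at most $\eta\mu^2$, and $|\nu-\nu_0|^2\leq2f$. The expected increase of $Q^2(X^\pm)$ is at most $2\eta\mu^2$. Since $dY^\pm=\pm(\nu-\nu_0)\,db+2g\,ds$, we get
\begin{equation}\label{eq:moments}
 \E f(X_{\mathfrak t}^\pm)+\E\int_0^{\mathfrak t}\bigl(f+|\nu-\nu_0|^2+|g|^2\bigr)(X^\pm)+\E|Y_{\mathfrak t}^\pm|^2\leq C\eta\mu^2 .
\end{equation}
In particular, the last two conditions in \eqref{eq:stop} cause the stopping with probability at most $C\eta$.

Let $\phi(z)=u(z)-\nu_0\cdot z$ and $N=\phi(X^+)-\phi(X^-)$. We have $D\phi\cdot\nu\geq Q-1\geq-f$ and $|L\phi|=2|g\cdot\nu_0|\leq2|g||\nu-\nu_0|$. The integrals against $dZ$ have zero covariation with $b$. It\^o's formula and \eqref{eq:moments} therefore give
\[
 \E[b_{\mathfrak t}N_{\mathfrak t}]=\sum_\pm\E\int_0^{\mathfrak t}(2D\phi\cdot\nu\pm b\,L\phi)(X^\pm)\geq-C\eta\mu^2 .
\]
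Put $d(z)=\phi(z-\nu_0/32)-\phi(z+\nu_0/32)\geq0$. Apply \eqref{eq:chord} between $X^-$ and $X^+$, passing through the points $Z\pm\nu_0/32$ when $|b|\geq1/16$. This yields
\[
 bN\leq|Y^+|^2+|Y^-|^2-\tfrac1{16}d(Z)\mathbf 1_{\{|b|\geq1/16\}} .
\]
Hence $\E[d(Z_{\mathfrak t});\,|b_{\mathfrak t}|\geq1/16]\leq C\eta\mu^2$.

The event $\{\max_{[0,s]}|b|<1/8,\ |b_s|\geq1/16\}$ has probability at least $\pi(s_1)>0$. It is independent of the event $\{\max_{[0,s]}\psi(Z)<1/2,\ d(Z_s)>\delta\mu^2\}$. By the preceding estimates, their intersection has probability at most $C\eta/\delta$. The second event therefore has probability at most $\delta$ if $\eta\leq c\delta^2\pi(s_1)$.
\end{proof}

\subsection{The alternative}

Consider a frame with $|q|=R=1$, and write $\|\zeta\|=|\zeta|_{e,\lambda}$. Set $M=768$, $r_0=1/(6M)$ and $\rho_0=r_0/32$. For a unit vector $e'$ with $|e'-e|\leq2M\lambda$, and for $\psi(z)<7/8$, define
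\[
 u^\pm_{e'}(z)=\pm\max_{\|\zeta\|\leq1/8}\bigl\{\pm\bigl(u(z+\zeta)-e'\cdot\zeta\bigr)-\Lambda\lambda^2\|\zeta\|^2\bigr\},
 \qquad F_{e'}=\lambda^{-2}(u^+_{e'}-u^-_{e'}).
\]

\begin{lemma}[Quadratic convolutions]\label{lem:conv}
For a sufficiently large absolute $\Lambda$, the following hold.
\begin{enumerate}
\item[(a)] $0\leq F_{e'}\leq C$, the function $F_{e'}$ is locally $C$-Lipschitz for $\|\cdot\|$, and $|F_{e'}-F_{e''}|\leq C|e'-e''|/\lambda$.
\item[(b)] $\pm\varepsilon\Delta u^\pm_{e'}\geq-C\lambda^2$ in distributions.
\item[(c)] If $u(z+\rho_0e')-u(z-\rho_0e')\geq2\rho_0-\delta\lambda^2$, then $F_{e'}(z)\leq\delta$.
\item[(d)] If $F_{e'}(z)$ and $F_{e''}(z)$ are at most $\delta\leq1/64$, then $|e'-e''|\leq C\sqrt\delta\,\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $(e'-e'')\cdot(e'+e'')=0$, we have $|(e'-e'')\cdot\zeta|\leq C\lambda|e'-e''|\,\|\zeta\|$. Together with \eqref{eq:flat}, this shows that all maximizers satisfy $\|\zeta\|\leq\rho_0/2$ when $\Lambda$ is large, and (a) follows.

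For (b), let a quadratic polynomial $\varphi$ with Hessian $X$ touch $u^+_{e'}$ from above at $z_0$, and let $x_1=z_0+\zeta$ correspond to a maximizer. Let $X'$ be the Hessian of $\Lambda\lambda^2\|\cdot\|^2$. By semiconvexity $X+X'\geq0$, and after increasing $X$ slightly we may assume $X+X'>0$. Near $(x_1,z_0)$,
\[
 u(x)\leq\varphi(z)+e'\cdot(x-z)+\Lambda\lambda^2\|x-z\|^2 .
\]
Minimizing over $z$ gives a quadratic polynomial that touches $u$ from above at $x_1$ and whose Hessian is at most both $X$ and $X'$. By \eqref{eq:visc}, $\varepsilon\tr X\geq-2\Lambda\lambda^2\|\nu\|^2$. Now $|Du(x_1)-e|\leq C\lambda$. If $C\lambda\leq1/2$ this gives $\|\nu\|\leq C$, and otherwise $\|\nu\|\leq1/\lambda\leq C$. Thus (b) holds for $u^+_{e'}$ in the viscosity sense, and hence in distributions. The proof for $u^-_{e'}$ is the same.

For (c), apply \eqref{eq:chord} in the direction $e'$, from $z-\rho_0e'$ to $z+\zeta$ and from $z+\zeta'$ to $z+\rho_0e'$, where $\zeta,\zeta'$ are the two maximizers. By \eqref{eq:norms}, the resulting errors are at most $C\lambda^2(\|\zeta\|^2+\|\zeta'\|^2)$, and a large $\Lambda$ absorbs them. In (d), we have $(e'-e'')\cdot\zeta\leq2\lambda^2(\delta+\Lambda\|\zeta\|^2)$. Take $\zeta$ parallel to $e'-e''$ with $|\zeta|=\sqrt\delta\,\lambda$.
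\end{proof}

\begin{proposition}[Flatness improves or the gradient bound drops]\label{prop:alt}
There are absolute constants $\eta,\theta_1,\theta_2\in(0,1/2)$ and $C_1>1$, with $C_1\theta_2\leq1/2$, such that every frame $(q,\lambda,R,\psi)$ at $x_0$ has a successor $(q',\lambda',R',\psi')$. This is a frame at $x_0$, with region contained in $\{\psi\leq1/4\}$, for which one of the following holds:
\begin{enumerate}
\item[(I)] $|q'|=|q|$, \ $|q'-q|\leq C\lambda|q|$, \ $\lambda'=\lambda/2$, \ $R'=\theta_1R$;
\item[(II)] $q'=(1-\eta\lambda^2)q$, \ $\lambda'=\min\{1,C_1\lambda\}$, \ $R'=\theta_2R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Normalize $|q|=R=1$. We will choose a small absolute $\tau$, put $\delta=\tau^3$, and then choose $\eta$. The constants $C$ do not depend on these choices. Let
\[
 \mathcal H=\{\psi\leq1/2,\ Q\geq1-\eta\lambda^2\}.
\]

We first show that $|\nu(x)-e|\leq M\lambda$ on $\mathcal H$. Put $\mu=|\nu(x)-e|/2$, and suppose that $\mu\geq\lambda$. By \eqref{eq:norms}, $2\psi-1$ is a cutoff of shape $(\nu(x),\mu,r)$ at $x$, where $r=\lambda/(12\mu)$. Use Lemma~\ref{lem:persist} with accuracy $1/16$ at time $r^2/100$. It gives a segment in $U$, of direction $\nu(x)$ and length $r/16$, along which $u$ increases by at least $r(1-\mu^2)/16$. Since $e\cdot\nu(x)=1-2\mu^2$, \eqref{eq:flat} yields $r\mu^2/16\leq2\lambda^2$. Thus $2\mu\leq M\lambda$.

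It follows that, for $x\in\mathcal H$, the function $2\psi-1$ is a cutoff of shape $(\nu(x),\lambda,r_0)$ at $x$. Let $Z(x)$ be the random point defined by $\cR g(x)=\E\,g(Z(x))$. For small $\tau$, the times $s\tau$ with $s\notin[\delta,\tau^{-1/2}]$ have total weight at most $\delta/3$. For the other times, the exponential term in Lemma~\ref{lem:persist} is at most $\delta/3$. That lemma and Lemma~\ref{lem:conv}(c) show, for small $\eta$, that
\begin{equation}\label{eq:likely}
 \psi(Z(x))\leq\tfrac34\quad\text{and}\quad F_{\nu(x)}(Z(x))\leq\delta
 \quad\text{with probability at least }1-\delta .
\end{equation}

Call a unit vector $e'$ \emph{good at $z$} if $|e'-e|\leq M\lambda$, $\psi(z)\leq4/5$ and $F_{e'}(z)\leq C_0\delta$. By Lemma~\ref{lem:conv}(a) and \eqref{eq:likely}, we can fix an absolute $C_0$ such that $\nu(x)$ is good at $Z(x')$ with probability at least $1-\delta$ whenever $x\in\mathcal H$ and $\|x'-x\|\leq\delta$. The good pairs $(z,e')$ form a compact set. Let $G(z)$ be a Borel selection of a good vector where one exists, and put $G(z)=(1-\lambda^2)e$ elsewhere. Define
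\[
 W=\cR G,\qquad \Psi=\frac{1-|W|^2}{\lambda^2}=\frac{2(1-W\cdot e)-|W-e|^2}{\lambda^2}.
\]
Since $|G-e|\leq M\lambda$ and $0\leq1-G\cdot e\leq M^2\lambda^2$, \eqref{eq:R1} gives
\begin{equation}\label{eq:Psi}
 \varepsilon|\Delta\Psi|+\varepsilon|D\Psi|^2\leq C/\tau .
\end{equation}
For $x,x'$ as above, Lemma~\ref{lem:conv}(d) gives $1-W(x')\cdot\nu(x)\leq C\delta\lambda^2$. Hence $\Psi\leq C_2\delta$ within $\|\cdot\|$-distance $\delta$ of $\mathcal H$, for an absolute $C_2$.

Suppose first that $\Psi(x_0)>2C_2\delta$. Let $\chi\geq0$ be smooth, equal to one on $(-\infty,1]$ and to zero on $[2,\infty)$. By \eqref{eq:Psi}, Lemma~\ref{lem:cutoff} applies to
\[
 f=\min\bigl\{1,\ \chi\bigl(\Psi/(C_2\delta)\bigr)+64\psi_+^2\bigr\}
\]
with an absolute $r\leq\delta$. It gives a cutoff $\psi'$ of shape $(e,\lambda,r_1)$, $r_1=r/6$, for which $\{\psi'\leq1\}$ lies in $\{\psi\leq1/4\}\setminus\mathcal H$. On this set $Q\leq1-\eta\lambda^2$. Put $C_1=3/r_1$ and $\theta_2=r_1^2/3$, and define $q',\lambda',R'$ by (II). Then $\psi'$ has shape $(e,\lambda',R')$. The left side of \eqref{eq:flat}, with $q'$ in place of $q$, is at most $3\lambda^2\leq2|q'|(C_1\lambda)^2\theta_2$. As \eqref{eq:flat} is automatic when $\lambda'=1$, we have obtained (II).

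Suppose now that $\Psi(x_0)\leq2C_2\delta$, and let $e'=W(x_0)/|W(x_0)|$. Then $|e'-e|\leq2M\lambda$ and $\cR(1-G\cdot e')(x_0)\leq C\delta\lambda^2$. The integrand equals $|G-e'|^2/2$ where a good vector exists, and it is at least $\lambda^2$ elsewhere. Let $\tilde F=(F_{e'}-C\psi_+^2)_+$, with $C$ so large that this function vanishes for $\psi\geq1/2$, and extend it by zero. Lemma~\ref{lem:conv}(a) gives
\[
 \cR\tilde F(x_0)\leq C\sqrt\delta\leq\tau/2 .
\]
By Lemma~\ref{lem:conv}(b), $\varepsilon\Delta\tilde F\geq-C$ on $\R^n$, so $\tilde F\leq\cR\tilde F+C\tau$. Put
\[
 f=\min\bigl\{1,\ (\cR\tilde F+\psi_+^2)/\tau\bigr\}.
\]
On $\{f<1\}$ we have $\psi<\sqrt\tau$ and $F_{e'}\leq C\tau$. By \eqref{eq:R2}, Lemma~\ref{lem:cutoff} applies with $r=c\tau^{3/4}$ and gives a cutoff $\psi'$ of shape $(e',\lambda/2,r/6)$. If $\psi'(x)\leq1$ and $|x'-x|_{e',\lambda/2}\leq r/6$, then $x$ and $x'$ are within $\|\cdot\|$-distance $Cr$ of one point of $\{f<1\}$. For small $\tau$ this gives $\psi(x)\leq1/4$ and
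\[
 |u(x')-u(x)-e'\cdot(x'-x)|\leq C\lambda^2(\tau+r^2)\leq2(\lambda/2)^2\,r/6 .
\]
This is (I), with $q'=e'$ and $\theta_1=r/6$.
\end{proof}

A \emph{chain} is a sequence of frames $\cF_j=(q_j,\lambda_j,R_j,\psi_j)$, $j\geq0$, each a successor of the preceding one.

\begin{lemma}[Counting the drops]\label{lem:count}
Let $0<\kappa<1$. If $\lambda_i>\kappa\lambda_0$ for all $i\leq j$ along a chain, then
\begin{equation}\label{eq:count}
 |q_j|\leq|q_0|\exp\bigl(-c\kappa^2\lambda_0^2\,(j+\log_2\kappa)\bigr).
\end{equation}
Consequently, for $H>0$ there is $J=J(\kappa,H)$ such that, if $4H\lambda_0^2\leq1$, then either $\lambda_j\leq\kappa\lambda_0$ for some $j\leq J$, or $|q_J|\leq(1-2H\lambda_0^2)|q_0|$.
\end{lemma}

\begin{proof}
If $N$ of the first $j$ steps are of type (II), then $C_1^N2^{N-j}>\kappa$, so $N\geq c(j+\log_2\kappa)$. Each such step multiplies $|q_i|$ by at most $1-\eta\kappa^2\lambda_0^2$.
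\end{proof}

\section{Estimates in a frame of small aperture}\label{sec:thin}

\subsection{The rescaled equation and equicontinuity}

Given a frame at $x_0$, use coordinates $x=(t,y)\in\R\times e^\perp$ and set
\[
 v(t,y)=\frac{u(x_0+R(te+\lambda y))-u(x_0)-|q|Rt}{|q|R\lambda^2}.
\]
We keep the names $\psi$ and $U$ in these coordinates. In this section $\lambda$ is small, depending on the parameters fixed beforehand. The symbol $o(1)$ denotes a quantity that tends to zero with $\lambda$ when those parameters are fixed, \emph{uniformly in $n$, $p$, $u$ and the frame}.

By \eqref{eq:flat}, $|v(x')-v(x)|\leq2$ if $[x,x']\subset U$ and $|x'-x|\leq1$. Put
\[
 \widehat Q^2=Q^2/|q|^2=1+2\lambda^2\bigl(v_t+\tfrac12|D_yv|^2\bigr)+\lambda^4v_t^2 .
\]
If $\widehat Q\leq1-2H\lambda^2$ along a segment, with $H\geq0$, then $v_t+\frac12|D_yv|^2\leq-H$ there. Hence
\begin{equation}\label{eq:HL}
 v(t+s,y+z)-v(t,y)\leq\frac{|z|^2}{2s}-Hs\qquad(s>0).
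\end{equation}
With $H=0$ this holds for every segment in $U$.

Let $A=\varepsilon\operatorname{diag}(1,\lambda^{-2}I)$ and $\Delta_A=\tr(AD^2\,\cdot\,)$. Equation \eqref{eq:norm} becomes
\begin{equation}\label{eq:v}
 \Delta_Av+D^2v[\beta]=0,\qquad \beta=(1+\lambda^2v_t,\,D_yv)/\widehat Q .
\end{equation}
No upper or lower bound on $A$ will be used. If $|D_yv|\leq N$ and $|v_t|\leq N/\lambda$ at a point, with $N$ fixed, then $v$ is smooth near that point and
\begin{equation}\label{eq:beta}
 \beta=\bigl(1+O(\lambda^2),\ D_yv+O(\lambda)\bigr).
\end{equation}
For a $\vartheta$-wide frame, and so for any frame with $\vartheta=1$, \eqref{eq:cutoff} reads
\begin{equation}\label{eq:psi}
 |D\psi|\leq\vartheta,\qquad D^2\psi\leq\vartheta^2I,\qquad A[D\psi]\leq\vartheta^2,\qquad\Delta_A\psi\leq\vartheta^2 .
\end{equation}

\begin{lemma}[Equicontinuity]\label{lem:mod}
For every $\delta>0$ there is $d>0$ such that, for small $\lambda$, $|v(x')-v(x)|\leq\delta$ whenever $x,x'\in\{\psi\leq3/4\}$ and $|x'-x|\leq d$.
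\end{lemma}

\begin{proof}
Write $x'=x+(s,z)$. For small $S>0$ and $\sigma\leq7/8$ let
\[
 \omega(S,\sigma)=\sup\Bigl\{v(x')-v(x)-\frac{|z|^2}{2S}:\ \psi(x)\leq\sigma,\ |s|\leq S,\ |z|\leq\frac1{16}\Bigr\}\leq2 .
\]
We claim that there are absolute $C_0,c_0$ such that, for small $\lambda$,
\begin{equation}\label{eq:modstep}
 \omega(S,\sigma)\leq\omega,\quad C_0\sqrt S\leq\omega\leq2
 \quad\Longrightarrow\quad\omega(S/2,\sigma-S^{1/4})\leq(1-c_0)\omega .
\end{equation}
Put $\phi(s)=\omega(e^{8(s-S)/S}-e^{-16})$ and $\kappa(x)=2(1+S^{-1/4}(\psi(x)-\sigma))_+^3$. It suffices to show that
\[
 v(x')-v(x)-|z|^2/S-\omega+\phi(s)-\kappa(x)\leq0
\]
on the set defining $\omega(S,\sigma)$; then $c_0=e^{-12}-e^{-16}$ works.

Suppose the maximum is positive. There $|z|^2/(2S)<\phi(s)\leq2$, so $s>-S$ and $|z|<1/16$. Also $s<S$ by \eqref{eq:HL}, and $\psi(x)<\sigma$ by the choice of $\kappa$. The maximum is therefore interior, with
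\[
 Dv(x')=(-\phi'(s),2z/S),\qquad Dv(x)=Dv(x')-D\kappa(x).
\]
Thus \eqref{eq:beta} applies at both points, and $|\beta(x)|^2\leq C/S$. Take the second derivative in the direction $(-\beta(x),\beta(x'))$, and add the operator $\Delta_A$ applied to the common translation of $x$ and $x'$. By \eqref{eq:v}, the second derivatives of $v$ cancel. Using \eqref{eq:psi}, we obtain
\begin{align*}
 0&\leq-4\phi''+\frac2S\Bigl(\frac{4|z|}S+6S^{-1/4}\Bigr)^2+CS^{-3/2}+o(1)\\
 &\leq\frac{-256(\phi+e^{-16}\omega)+128\phi}{S^2}+CS^{-3/2}+o(1).
\end{align*}
This is impossible if $C_0$ is large, and \eqref{eq:modstep} follows.

Iterate \eqref{eq:modstep} with $S_j=2^{-j}S_0$, where $S_0$ is so small that $C_0\sqrt{S_0}\leq2$ and $\sum S_j^{1/4}\leq1/8$. For each fixed $j$ and small $\lambda$ we get $\omega(S_j,3/4)\leq2(1-c_0)^j$, which proves the lemma.
\end{proof}

\subsection{The barycentric envelope}

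Let $T_0=10^{-6}$. For $x=(t,y)$ with $\psi(x)\leq2/3$, and for $0<T\leq T_0$, define
\begin{equation}\label{eq:env}
 v_T(x)=\min\sum_ia_i\Bigl(v(t_i,y_i)+\frac{|y_i-y|^2}{2T}+\frac{(t_i-t)^2}{2\lambda}\Bigr),
 \qquad\cD(x,T)=v(x)-v_T(x).
\end{equation}
The minimum is over finite families with $a_i>0$, $\sum a_i=1$, $\sum a_iy_i=y$, and $|t_i-t|,|y_i-y|\leq1/32$. By Carath\'eodory's theorem it is attained, and it is continuous in $(x,T)$. The \emph{defect} $\cD$ lies in $[0,2]$ and is nondecreasing in $T$.

The minimum in \eqref{eq:env} is the value of a convex envelope at the center of a ball. Hence there is a vector $w$ such that
\begin{equation}\label{eq:support}
 v(t',y')+\frac{|y'-y|^2}{2T}+\frac{(t'-t)^2}{2\lambda}\geq v_T(x)+w\cdot(y'-y)
\end{equation}
for $|t'-t|,|y'-y|\leq1/32$, with equality at every point $x_i=(t_i,y_i)$ of an optimal family. Take $t'=t$ and $|y'-y|=\sqrt T$, and then use the equality at $x_i$. This gives
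\begin{equation}\label{eq:contact}
 |w|\leq3/\sqrt T,\qquad|y_i-y|\leq7\sqrt T,\qquad|t_i-t|\leq4\sqrt\lambda .
\end{equation}
The points $x_i$ are thus interior, and
\begin{equation}\label{eq:side}
 Dv(x_i)=\Bigl(\frac{t-t_i}\lambda,\ w-\frac{y_i-y}T\Bigr).
\end{equation}
Averaging \eqref{eq:support} over an optimal family for a nearby point $(t,y')$ shows that $v_T$ is locally Lipschitz in $y$ with constant $3/\sqrt T$.

We also record a sharper bound for $|y_i-y|$. Mix an optimal family with the point mass at $x_i$, in equal proportions. The mixture has $y$-barycenter $y'=(y+y_i)/2$ and $y$-variance $V\geq|y_i-y|^2/4$. Using it in $v_{2T}(t,y')$, and using \eqref{eq:support} at $(t,y')$, we find $\cD((t,y'),2T)\geq V/(4T)$. Therefore, whenever the right side is defined,
\begin{equation}\label{eq:spread}
 |y_i-y|^2\leq16T\,\cD((t,y'),2T).
\end{equation}

All remaining maximum principles concern functions of the form
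\begin{equation}\label{eq:M}
 \cM(x,z,T)=v(x)-v_T(\bar x)-\phi(x,T)-\frac{|z|^2}{2S(x,T)},\qquad\bar x=x-(s,z),
\end{equation}
where $\phi$ and $S>0$ are $C^1$. We call the number $s$ the \emph{shift}.

\begin{lemma}[Inequality at a maximum]\label{lem:max}
Suppose that $\cM$ has a local maximum at a point where $\psi(\bar x)<2/3$ and $T<T_0$. Let $w$ be the value of $z/S$ there, and put $\Phi=\phi-\frac12|w|^2S$, with $w$ held constant. Then, at that point,
\[
 |w|\leq3/\sqrt T,\qquad D_yv(x)=w+D_y\Phi .
\]
If moreover $\phi$ and $S$ are $C^2$ nearby, and $|D_x\Phi|$, $1/T$ and $1/S$ are at most a fixed number, then \eqref{eq:beta} holds at $x$ and
\begin{equation}\label{eq:max}
 0\leq\cL\Phi+\frac3S\bigl(|D_y\Phi|^2+|w|^2\,\Gamma(S)\bigr)+o(1).
\end{equation}
Here, with $\beta=\beta(x)$,
\[
 \cL f=\Delta_Af+D^2_{x,T}f[(\beta,-1)],\qquad
 \Gamma(f)=A[D_xf]+(\beta\cdot D_xf-f_T)^2 .
\]
\end{lemma}

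\begin{proof}
Fix the weights $a_i$ of an optimal family for $v_T(\bar x)$. Regard its points $x_i$ as free variables, and put $\bar y=\sum a_iy_i$ and $z=y-\bar y$. The function
\[
 v(x)-\sum_ia_i\Bigl(v(x_i)+\frac{|y_i-\bar y|^2}{2T}+\frac{(t_i-t+s)^2}{2\lambda}\Bigr)-\phi-\frac{|z|^2}{2S}
\]
has a local maximum in $(x,(x_i),T)$. Translating all the $y_i$ gives $\sum a_iD_yv(x_i)=w$, so $w$ is the vector in \eqref{eq:contact} and \eqref{eq:side}. Write
\begin{equation}\label{eq:square}
 \phi+\frac{|z|^2}{2S}=\Phi+w\cdot z+\frac{|z-Sw|^2}{2S}.
\end{equation}
Varying $x$ gives $D_yv(x)=w+D_y\Phi$ and $|v_t(x)|\leq|\Phi_t|+4/\sqrt\lambda$. Under the additional hypotheses, \eqref{eq:beta} therefore holds at $x$ and, uniformly in $i$, at the points $x_i$.

Take the second derivative in the direction $\dot x=\beta(x)$, $\dot x_i=\beta(x_i)$, $\dot T=-1$. Add the operator $\Delta_A$ applied to the common translation of all the points. The sum is nonpositive, and the second derivatives of $v$ cancel by \eqref{eq:v}. The term $|y_i-\bar y|^2/(2T)$ has second derivative
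\[
 \frac1T\Bigl|\dot y_i-\dot{\bar y}+\frac{y_i-\bar y}T\Bigr|^2=o(1)
\]
by \eqref{eq:side}. The term with $\lambda$ in the denominator contributes $O(\lambda^3)$. Neither term changes under a common translation. Finally, $\dot z=D_y\Phi+o(1)$, and \eqref{eq:square} contributes
\[
 \cL\Phi+S^{-1}\bigl(|\dot z-\dot Sw|^2+|w|^2A[D_xS]\bigr).
\]
This proves \eqref{eq:max}.
\end{proof}

\subsection{A linear bound for the defect and a bound in the shift}

\begin{lemma}[Linear bound]\label{lem:linear}
There is an absolute $C_3$ such that $\cD(x,T)\leq C_3T+o(1)$, uniformly for $\psi(x)\leq1/2$ and $0<T\leq T_0$.
\end{lemma}

\begin{proof}
Let $T_1<T_0$ be a small absolute constant; the range $T\geq T_1$ is trivial. Fix $\delta>0$. By \eqref{eq:contact} and Lemma~\ref{lem:mod}, there is $T_\delta\in(0,T_1)$ with $\cD(\cdot,T_\delta)\leq\delta$ for small $\lambda$. Consider \eqref{eq:M} with shift zero and
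\[
 \kappa=\frac5{T_1}\bigl(1+(\tfrac58-\psi(x))^{-16}\bigr),\qquad
 \phi=\kappa\,(T-T^{5/4})+\delta,\qquad S=\kappa T^{5/2},
\]
on the set where $\psi(x)<5/8$, $|z|\leq1/32$ and $T_\delta\leq T\leq T_1$. It suffices to prove that $\cM\leq0$.

The Lipschitz bound for $v_T$ gives
\[
 \cM\leq\cD(x,T)+\frac{9S}{2T}-\phi\leq\cD(x,T)-\frac{\kappa T}2-\delta .
\]
Where $\cM>0$ we thus have $\kappa T\leq4$, $T_\delta<T<T_1$, and $|z|^2\leq8S\leq32T^{3/2}$. A positive supremum is therefore attained at an interior point.

At that point, write $\Phi=\kappa\,\omega(T)+\delta$. Then $0\leq\omega\leq T$, $|\omega'|\leq C$ and $\omega''\leq-\frac5{16}T^{-3/4}$. The derivatives of $\kappa$ with respect to $\psi$ satisfy $0\leq\kappa'\leq C\kappa T^{-1/16}$ and $0\leq\kappa''\leq C\kappa T^{-1/8}$, with $C$ independent of $T_1$. Hence
\[
 |D_x\Phi|\leq C\kappa T^{15/16},\qquad|\beta|\leq CT^{-1/2},\qquad\Gamma(S)\leq C\kappa^2T^3 .
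\]
By \eqref{eq:psi} and \eqref{eq:max},
\[
 0\leq\kappa\bigl(-\tfrac5{16}T^{-3/4}+CT^{-5/8}\bigr)+o(1).
\]
This is a contradiction if $T_1$ is small.
\end{proof}

We now fix an absolute $T_*>0$ with
\begin{equation}\label{eq:Tstar}
 4T_*\leq T_0,\qquad\sqrt{32C_3}\,T_*\leq1/128 .
\end{equation}

\begin{lemma}[Lipschitz bound in the shift]\label{lem:shift}
There is an absolute $C_4$ with the following property. Suppose that $a,a'\in\R$, $0\leq s_0\leq1/32$, and
\begin{equation}\label{eq:shifthyp}
 v(t+s_0,y)-v_T(t,y)\leq aT+a'\qquad\text{for }\psi(t,y)\leq\tfrac12,\ |T-T_*|\leq\tfrac12T_* .
\end{equation}
Then, for $0\leq s\leq1/32$,
\[
 v(s_0-s,0)-v_{T_*}(0,0)\leq aT_*+a'+C_4s+o(1),
\]
where the error is uniform in $a,a',s_0,s$.
\end{lemma}

\begin{proof}
Rescale the function $u^-_e$ of Lemma~\ref{lem:conv} in the same way as $u$, mollify it, and subtract one. We obtain a smooth function $v_*$ on $\{\psi<2/3\}$ such that $h=v-v_*$ satisfies
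\begin{equation}\label{eq:h}
 0\leq h\leq4,\qquad|Dv_*|\leq C,\qquad D^2v_*\leq CI,\qquad\Delta_Av_*\leq C .
\end{equation}
Let $L=3\sqrt{2/T_*}$ and fix $\delta>0$. For large constants $\kappa_0\geq32$ and $K_0$, put
\[
 \kappa=\kappa_0+\bigl(\tfrac14-\psi(x)\bigr)^{-4}+\bigl(\tfrac14T_*^2-(T-T_*)^2\bigr)^{-4},
 \qquad K=K_0(\kappa-h^2).
\]
Thus $K_0\kappa/2\leq K\leq K_0\kappa$. The constants $c,C$ below are independent of $\kappa_0$ and $K_0$. Consider \eqref{eq:M} with shift $s_0-s$ and
\[
 S=Ks+\delta,\qquad\phi=aT+a'+L^2S,
\]
on the set where $\psi(x)<1/4$, $|T-T_*|<T_*/2$, $|z|\leq1/32$ and $0\leq s\leq1/32$. Here $s$ is also a variable. It suffices to prove that $\cM\leq0$ for small $\lambda$.

By \eqref{eq:shifthyp} and the Lipschitz bound for $v_T$,
\[
 \cM\leq v(x)-v(x+(s,0))-L^2\delta/2 .
\]
So Lemma~\ref{lem:mod} gives $s\geq s_\delta>0$ wherever $\cM>0$. Also $aT+a'\geq-2$ by \eqref{eq:shifthyp}, so $L^2S+|z|^2/(2S)\leq6$ there. It follows that $K\leq C/s_\delta$, $|z|\leq2\sqrt{T_*}$, and $sK_0\kappa\leq C$. For large $K_0$, a positive supremum is therefore attained at an interior point.

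Put $\ell=L^2-|w|^2/2\in[L^2/2,L^2]$, so that $\Phi=aT+a'+\ell S$. Varying $x$ with $\bar x$ fixed gives $Dv(x)=(-\ell K,w)+\ell sD_xK$. Equivalently,
\[
 (1+2\ell sK_0h)\,Dv(x)=(-\ell K,w)+\ell sK_0\,(D_x\kappa+2hDv_*).
\]
The factor on the left lies in $[1,C]$, and $|D_x\kappa|\leq C\kappa^{5/4}$. Consequently
\[
 |D_yv|\leq C\kappa^{1/4},\qquad-CK_0\kappa\leq v_t\leq-cK_0\kappa .
\]
In particular $v$ is smooth near $x$, and the second part of Lemma~\ref{lem:max} applies. We have $|\beta|^2\leq C\kappa^{1/2}$. By \eqref{eq:v}, \eqref{eq:psi} and \eqref{eq:h}, for large $K_0$,
\[
 \Gamma(h)\geq(\beta\cdot Dh)^2\geq cK_0^2\kappa^2,\qquad
 \cL h\geq-C\kappa^{1/2},\qquad\cL\kappa\leq C\kappa^2,\qquad\Gamma(\kappa)\leq C\kappa^3 .
\]
Therefore $\cL\Phi\leq\ell sK_0(C\kappa^2-2\Gamma(h))$. Since $S\geq sK_0\kappa/2$,
\[
 \frac3S\bigl(|D_y\Phi|^2+|w|^2\Gamma(S)\bigr)\leq CsK_0\Bigl(\kappa^2+\frac{\Gamma(h)}{\kappa_0}\Bigr).
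\]
Choose first $\kappa_0$ and then $K_0$ large. The right side of \eqref{eq:max} is then at most $-cs_\delta+o(1)$, a contradiction.
\end{proof}

\subsection{Change of frame}

A \emph{descendant} of $\cF$ is a frame $\cF'=(q',\lambda',R',\psi')$ obtained from $\cF$ by a bounded number of successors, shortenings and recenterings, with the factors $\vartheta$ bounded below. These bounds count among the fixed parameters. We write
\[
 \varrho=R'/R,\qquad E=(\lambda'/\lambda)^2 .
\]
Then $\varrho\leq1$, $\varrho\sqrt E\leq1$, $|e'-e|=O(\lambda)$ and $|q'|/|q|=1+O(\lambda^2)$. We denote the defect in $\cF'$ by $\cD'$, and use the same letter for a point in both systems of coordinates.

\begin{lemma}[Invariance of the defect]\label{lem:change}
If $\psi(x),\psi'(x)\leq2/3$ and $T\leq T_0$, then
\[
 \varrho E\,\cD'(x,T)\leq\cD(x,\varrho T)+o(1).
\]
The reverse inequality also holds, up to $o(1)$, if an optimal family for $\cD(x,\varrho T)$ satisfies $|y_i-y|\leq\varrho\sqrt E/64$.
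\end{lemma}

\begin{proof}
By \eqref{eq:contact} and Lemma~\ref{lem:mod}, replacing every $t_i$ by $t$ in an optimal family costs $o(1)$. The new family has barycenter $x$. A bounded displacement $(0,z')$ in the coordinates of $\cF'$ becomes $(O(\lambda^2),z)$ in those of $\cF$, with $|z|=(1+o(1))\varrho\sqrt E\,|z'|$. The corresponding statement holds with the frames interchanged. Moreover $v=(|q'|/|q|)\varrho E\,v'$ plus an affine function, which cancels at the barycenter. Thus the family can be used in the other frame, with an error $o(1)$, provided it satisfies the size restriction in \eqref{eq:env}. In the first direction this follows from \eqref{eq:contact} and $\varrho\sqrt E\leq1$. In the second it follows from the hypothesis.
\end{proof}

\begin{lemma}[A small defect improves flatness]\label{lem:small}
For $0<\kappa<1$ there are $J$ and $a_1>0$ such that the following holds for small $\lambda$. If $\cD(\cdot,2T_*)\leq a_1$ on $\{\psi\leq1/2\}$, then every chain starting from $\cF$ has $\lambda_j\leq\kappa\lambda$ for some $j\leq J$.
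\end{lemma}

\begin{proof}
Take $H=C_4+2$ and $J=J(\kappa,H)$ from Lemma~\ref{lem:count}. Put $s=a_1=\min\{1/32,\theta_1^J,\theta_2^J\}$. If the conclusion fails, then $\widehat Q\leq1-2H\lambda^2$ on the region of $\cF_J$. This region contains the segment from $(-s,0)$ to the origin, so \eqref{eq:HL} gives $v(-s,0)-v(0,0)\geq Hs$. But Lemma~\ref{lem:shift}, with $s_0=a=0$ and $a'=a_1$, bounds this difference by $(1+C_4)s+o(1)$.
\end{proof}

\begin{lemma}[Apertures stay bounded]\label{lem:bounded}
There is an absolute $C_5$ with the following property. Let a chain start from a descendant of $\cF$ whose region lies in $\{\psi\leq1/2\}$. There is $j_0$, depending only on the bounds for this descendant, such that $\lambda_j\leq C_5\lambda$ for each fixed $j\geq j_0$ and small $\lambda$.
\end{lemma}

\begin{proof}
Take $J$ and $a_1$ from Lemma~\ref{lem:small} with $\kappa=1/2$. By Lemmas~\ref{lem:linear} and~\ref{lem:change}, the defect in $\cF_i$ at $2T_*$ is at most $2C_3T_*(\lambda/\lambda_i)^2+o(1)$. Hence there is an absolute $C$ such that, whenever $\lambda_i\geq C\lambda$, the aperture is halved within $J$ further steps. It therefore falls below $C\lambda$ after a bounded number of steps. One step multiplies it by at most $C_1$, so afterwards it does not exceed $CC_1^{J+1}\lambda$.
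\end{proof}

\subsection{Strict decay of the defect}

\begin{proposition}[Strict gain]\label{prop:gain}
There is an absolute $\vartheta_*\in(0,1)$ with the following property. For every $a_0>0$ there are $\theta\in(0,T_*/2)$ and $s_0>0$ such that, in any $\vartheta_*$-wide frame of small aperture, and for any $a\geq a_0$, the bound
\begin{equation}\label{eq:gainhyp}
 \cD(x,T)\leq aT\qquad(\psi(x)\leq\tfrac23,\ \theta\leq T\leq2T_*)
\end{equation}
implies $\cD(0,T_*)\leq aT_*-s_0$.
\end{proposition}

\begin{proof}
Let
\[
 \chi(T)=1-\frac T{2T_*}+\frac T{2T_*}\log\frac T{2T_*},\qquad
 H=\frac{C_4+2}{\chi(3T_*/2)}.
\]
On $(0,2T_*]$ the function $\chi$ decreases from one to zero, and $\chi''=1/(2T_*T)$. The constant $H$ is absolute.

We first show that there are $\theta,d>0$, depending only on $a_0$, such that every $x$ with $\psi(x)\leq2/3$ satisfies
\begin{equation}\label{eq:either}
 \cD(x,\theta)\leq a_0\theta/2\qquad\text{or}\qquad\widehat Q\leq1-2H\lambda^2\ \text{ on }B_d(x).
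\end{equation}
Recenter the frame at $x$ with $\sigma=2/3$ and $\vartheta=1/3$, and start a chain. Apply Lemma~\ref{lem:count} with $H$ and with $\kappa<1$ so small that $9C_3\kappa^2\leq a_0/4$. If $|q_J|\leq(1-2H\lambda^2)|q|$, the second statement in \eqref{eq:either} holds, because the region of $\cF_J$ contains a ball about $x$ of radius $d=d(J)$. Otherwise some $\cF_j$ with $j\leq J$ has $E\leq9\kappa^2$. If $\theta=\theta(J)$ is small, \eqref{eq:contact} allows us to use the reverse inequality of Lemma~\ref{lem:change}. Lemma~\ref{lem:linear} in the frame $\cF_j$ then gives $\cD(x,\theta)\leq9C_3\kappa^2\theta+o(1)$. This proves \eqref{eq:either}.

Choose $s_0>0$ with $Hs_0\leq\min\{1,a_0\theta/2\}$ and $s_0+\sqrt{10s_0}<\min\{d,1/64\}$. Consider \eqref{eq:M} with shift $s_0$ and
\[
 S=s_0,\qquad\phi=aT-Hs_0\bigl(\chi(T)-\zeta(x)\bigr),\qquad\zeta=(16\psi-9)_+^3,
\]
on the set where $\psi(x)\leq5/8$, $|z|\leq1/64$ and $\theta\leq T\leq2T_*$. We claim that $\cM\leq0$. By \eqref{eq:HL},
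\begin{equation}\label{eq:Mbound}
 \cM\leq\cD(\bar x,T)-aT+Hs_0\bigl(\chi(T)-\zeta(x)\bigr).
\end{equation}
Suppose the maximum is positive. There $|z|^2\leq10s_0$, so $|x-\bar x|<\min\{d,1/64\}$. By \eqref{eq:gainhyp} and \eqref{eq:Mbound}, $T<2T_*$ and $\psi(x)<5/8$. To exclude $T=\theta$, use \eqref{eq:either} at $\bar x$. In the first case the right side of \eqref{eq:Mbound} is nonpositive. In the second, \eqref{eq:HL} improves \eqref{eq:Mbound} by $Hs_0$, with the same result. So the maximum is interior.

We have $|D_x\Phi|\leq CHs_0\vartheta_*\leq C$ and $|\beta|^2\leq C/T$. Hence \eqref{eq:max} gives
\[
 0\leq Hs_0\Bigl(-\frac1{2T_*T}+\frac{C\vartheta_*^2}T+CH\vartheta_*^2\Bigr)+o(1).
\]
This is impossible for a small absolute $\vartheta_*$, and the claim follows.

Taking $z=0$, we obtain \eqref{eq:shifthyp} with $a'=-(C_4+2)s_0$. Lemma~\ref{lem:shift} with $s=s_0$ now gives $\cD(0,T_*)\leq aT_*-2s_0+o(1)$.
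\end{proof}

For $0\leq\sigma\leq1/2$ define
\[
 a(\sigma)=\limsup_{T\to0}\ \limsup_{\lambda\to0}\ \sup\frac{\cD(x,T)}T .
\]
The supremum is over all $n$, $p$, $u$, all frames of aperture $\lambda$, and all $x$ with $\psi(x)\leq\sigma$. The function $a$ is nondecreasing, and $a\leq C_3$ by Lemma~\ref{lem:linear}.

\begin{proposition}[The defect is $o(T)$]\label{prop:vanish}
One has $a(1/4)=0$.
\end{proposition}

\begin{proof}
Let $\sigma\in(1/4,1/3)$ be a point of continuity of $a(\cdot)$, and suppose that $a=a(\sigma)>0$. Let $C_6$ be a large absolute constant, specified below. Take $\theta$ and $s_0$ from Proposition~\ref{prop:gain} with $a_0=a/C_6$, and fix $\delta>0$ with $3\delta T_*<s_0$. Choose $\sigma'\in(\sigma,1/2)$ with $a(\sigma')<a+\delta$.

There are arbitrarily small $T$ for which we can find frames, with $\lambda\to0$, and points $x$ satisfying
\begin{equation}\label{eq:extremal}
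 \psi(x)\leq\sigma,\qquad\cD(x,T)\geq(a-\delta)T .
\end{equation}
Recenter such a frame at $x$ with $\vartheta=\sigma'-\sigma$, and start a chain. Let $\varrho_j,E_j$ be the ratios of its members relative to the original frame. By Lemma~\ref{lem:bounded}, $E_j\leq C_5^2$ for $j\geq j_0$, with $j_0$ independent of $T$. The products $\varrho_jE_j$ then decay geometrically, and each is at least $c$ times the preceding one. Let $j\geq j_0$ be the first index with $\varrho_jE_j\leq C_6T/T_*$. It is bounded in terms of $T$ and $j_0$. If $T$ is small, then $j>j_0$, and so
\[
 E:=\varrho_jE_jT_*/T\in[cC_6,C_6].
\]
We choose $C_6$ so that $cC_6\geq\max\{1,C_5^2/\vartheta_*^2\}$. Shorten $\cF_j$ with $\vartheta^2=E_j/E$. This gives a $\vartheta_*$-wide descendant $\cF'$ at $x$, with ratios $\varrho=T/T_*$ and $E\in[1,C_6]$. Its region lies in $\{\psi\leq\sigma'\}$.

Since $a(\sigma')<a+\delta$ and $T$ is small, Lemma~\ref{lem:change} gives, for small $\lambda$,
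\[
 \cD'(\cdot,T')\leq\frac{a+2\delta}E\,T'\qquad\text{on }\{\psi'\leq\tfrac23\},\quad\theta\leq T'\leq2T_* .
\]
By monotonicity in $T'$, only finitely many values need to be checked here. Proposition~\ref{prop:gain} yields
\[
 \cD'(x,T_*)\leq\frac{a+2\delta}E\,T_*-s_0 .
\]
On the other hand, by \eqref{eq:spread}, Lemma~\ref{lem:linear} and \eqref{eq:Tstar}, an optimal family for $\cD(x,T)$ satisfies $|y_i-y|\leq\varrho/128+o(1)$. The reverse inequality in Lemma~\ref{lem:change} and \eqref{eq:extremal} therefore give
\[
 \cD'(x,T_*)\geq\frac{a-\delta}E\,T_*-o(1).
\]
Hence $s_0\leq3\delta T_*$, contrary to the choice of $\delta$.
\end{proof}

\section{Proof of the H\"older and weighted estimates}

\subsection{Improvement of flatness and iteration}

\begin{proposition}[Improvement of flatness]\label{prop:improve}
There are absolute $\lambda_*\in(0,1)$ and $J_*$ such that every chain with $\lambda_0\leq\lambda_*$ has $\lambda_j\leq\lambda_0/2$ for some $j\leq J_*$.
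\end{proposition}

\begin{proof}
Work in the frame $\cF_0$, with $\lambda=\lambda_0$. For $j\geq1$, the region of $\cF_j$ lies in $\{\psi\leq1/4\}$. Take $J$ and $a_1$ from Lemma~\ref{lem:small} with $\kappa=1/(2C_5)$, and fix a large absolute $j$. By Lemma~\ref{lem:bounded}, $\lambda_j\leq C_5\lambda$. We may assume that $\lambda_j>\lambda/2$. By Lemma~\ref{lem:change}, the defect in $\cF_j$ at $2T_*$ is then at most
\[
 4\varrho_j^{-1}\sup_{\{\psi\leq1/4\}}\cD(\cdot,2T_*\varrho_j)+o(1).
\]
The ratio $\varrho_j\leq2^{-j}$ takes only finitely many values. By Proposition~\ref{prop:vanish}, the last expression is at most $a_1$ if $j$ was chosen large and $\lambda$ is small. Lemma~\ref{lem:small}, applied to $\cF_j$, gives the conclusion with $J_*=j+J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\sup_{B_{2r}}Q=1$. Let $x_0\in B_r$, let $q_0$ be any unit vector, and put
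\[
 \psi_0(x)=\frac3r\Bigl(\sqrt{r^2+|x-x_0|^2}-r\Bigr),\qquad R_0=\frac r{3\sqrt{1+\varepsilon n}}.
\]
Then $(q_0,1,R_0,\psi_0)$ is a frame at $x_0$, with region inside $B_r(x_0)$. This is the only place where $n$ enters. Start a chain from this frame. We claim that
\begin{equation}\label{eq:decay}
 |q_j|\lambda_j\leq Ce^{-cj}.
\end{equation}
Let $j_1\leq\infty$ be the first index with $\lambda_{j_1}\leq\lambda_*$. By \eqref{eq:count} and the monotonicity of $|q_j|$, we have $|q_j|\leq Ce^{-c\min\{j,j_1\}}$. For $j\geq j_1$, repeated use of Proposition~\ref{prop:improve} gives $\lambda_j\leq C2^{-(j-j_1)/J_*}$. This proves \eqref{eq:decay}.

Put $\rho_j=\lambda_jR_j$, so that $c\rho_j\leq\rho_{j+1}\leq\rho_j/2$. By \eqref{eq:flat},
\[
 |u(x)-u(x_0)-q_j\cdot(x-x_0)|\leq2|q_j|\lambda_j\rho_j\qquad(|x-x_0|\leq\rho_j).
\]
In view of \eqref{eq:decay}, there is an absolute $\alpha\in(0,1)$ with the following property. For each $\rho\leq R_0$, some affine function approximates $u$ on $B_\rho(x_0)$ within $C\rho(\rho/R_0)^\alpha$. Call its slope $q(x_0,\rho)$. Comparing the approximations at successive dyadic radii gives
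\[
 |q(x_0,\rho)-Du(x_0)|\leq C(\rho/R_0)^\alpha .
\]
If $x,x'\in B_r$ and $\rho=2|x-x'|\leq R_0$, compare the approximations at $x$ and $x'$ on $B_{\rho/2}(x)$. We get $|Du(x)-Du(x')|\leq C(|x-x'|/R_0)^\alpha$. For larger distances this follows from $Q\leq1$.
\end{proof}

\subsection{Weighted derivatives and entire solutions}\label{sec:weighted}

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
In this proof, constants may depend on $n$, $p$, $k$ and $s$. Normalize $r=1$ and $\sup_{B_2}Q=1$. Let $x\in B_1$ with $Q(x)>0$. By Theorem~\ref{thm:main}, there is a radius $d=c(n,p)Q(x)^{1/\alpha}\leq1/4$ such that
\[
 \tilde u(y)=\frac{u(x+dy)-u(x)}{d\,Q(x)}
\]
satisfies $|D\tilde u(0)|=1$ and $[D\tilde u]_{C^{0,\alpha}(B_1)}\leq1/2$. The equation for $\tilde u$ is nondegenerate, with H\"older continuous coefficients. Schauder estimates give
\[
 |D^{k+1}u(x)|\leq C(n,p,k)\,Q(x)^{1-k/\alpha},\qquad
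 |D^kN_s(x)|\leq CQ(x)^{s/2-k/\alpha}.
\]
For $k=1$ and $s\geq2/\alpha$, the first bound is \eqref{eq:weighted}. The field $N_s$ is continuous, vanishes on the critical set, and has bounded derivative elsewhere. It is therefore locally Lipschitz.

Now let $s\alpha>2k$. Locally $Q\leq C\operatorname{dist}(\cdot,\{Q=0\})^\alpha$, so
\[
 |D^jN_s|\leq C\operatorname{dist}(\cdot,\{Q=0\})^{s\alpha/2-j}\qquad(0\leq j\leq k)
\]
near any critical point. Extended by zero, these derivatives are continuous. For $j<k$ they are also differentiable at the critical points, with derivative zero. Hence $N_s\in C^k$.
\end{proof}

\begin{corollary}[Liouville theorem]\label{cor:liouville}
Let $\alpha$ be the absolute constant in Theorem~\ref{thm:main}. If $p>2$ and $u$ is $p$-harmonic in $\R^n$ with $u(x)=o(|x|^{1+\alpha})$ as $|x|\to\infty$, then $u$ is affine.
\end{corollary}

\begin{proof}
The classical interior gradient bound gives $\sup_{B_{2r}}Q=o(r^\alpha)$. Let $r\to\infty$ in \eqref{eq:main}.
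\end{proof}

\section*{Further remarks}

The proof gives no numerical value for $\alpha$, and the planar solutions show that $\alpha\leq1/3$. We do not decide whether $1/3$ is admissible, or whether the planar exponent is optimal in every dimension. Since $2/\alpha\geq6$, Theorem~\ref{thm:weighted} does not settle whether $u\in W^{2,2}_{\rm loc}$ for all $n$ and $p$, which is the case $s=2$. Its range of weights improves on \cite{DFZZ,Sarsa,Kim} when $n\geq3$ and $p$ exceeds an absolute constant. The growth of the constant in \eqref{eq:main} as $p\downarrow2$ comes from the normalization \eqref{eq:norm} and does not affect the exponent. The argument relies on the maximum principle and makes no assertion about systems.

\begingroup\small
\begin{thebibliography}{99}
\bibitem{ALL}
O. Alvarez, J.-M. Lasry and P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. \textbf{76} (1997), 265--288.

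\bibitem{BDW}
A. Kh. Balci, L. Diening and M. Weimar, \emph{Higher order Calder\'on--Zygmund estimates for the $p$-Laplace equation}, J. Differential Equations \textbf{268} (2020), 590--635.

\bibitem{BDN}
L. Behn, L. Diening and S. Nowak, \emph{On gradient regularity of $p$-harmonic functions and the $C^{p'}$-conjecture}, preprint (2026), arXiv:2612.21231.

\bibitem{CE}
M. G. Crandall and L. C. Evans, \emph{A remark on infinity harmonic functions}, Electron. J. Differ. Equ. Conf. \textbf{6} (2001), 123--129.

\bibitem{DiB}
E. DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. \textbf{7} (1983), 827--850.

\bibitem{DFZZ}
H. Dong, F. Peng, Y. R.-Y. Zhang and Y. Zhou, \emph{Hessian estimates for equations involving $p$-Laplacian via a fundamental inequality}, Adv. Math. \textbf{370} (2020), 107212.

\bibitem{ESavin}
L. C. Evans and O. Savin, \emph{$C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions}, Calc. Var. Partial Differential Equations \textbf{32} (2008), 325--347.

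\bibitem{ESmart}
L. C. Evans and C. K. Smart, \emph{Everywhere differentiability of infinity harmonic functions}, Calc. Var. Partial Differential Equations \textbf{42} (2011), 289--299.

\bibitem{IL}
H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations \textbf{83} (1990), 26--78.

\bibitem{IM}
T. Iwaniec and J. J. Manfredi, \emph{Regularity of $p$-harmonic functions on the plane}, Rev. Mat. Iberoamericana \textbf{5} (1989), 1--19.

\bibitem{Kim}
S. Kim, \emph{An effective improvement of weighted second-order regularity for scalar $p$-Laplace equations}, preprint (2026), arXiv:2611.38914.

\bibitem{Lee}
T. Lee, \emph{Sharp gradient estimates for the $p$-Poisson equation in dimensions three and four}, preprint, arXiv:2612.41220.

\bibitem{Lewis}
J. L. Lewis, \emph{Regularity of the derivatives of solutions to certain degenerate elliptic equations}, Indiana Univ. Math. J. \textbf{32} (1983), 849--858.

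\bibitem{MWZ}
D. Ma, P. Wang and H. Zhu, \emph{The $C^{p'}$-regularity conjecture at large exponents}, preprint (2026), arXiv:2612.05326.

\bibitem{Nys}
K. Nystr\"om, \emph{Uniform interior estimates for $p$-harmonic gradients}, preprint (2026), arXiv:2612.26771.

\bibitem{OpenAI}
OpenAI, \emph{Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions}, preprint (2026), \url{https://github.com/openai/math}.

\bibitem{Cp}
\emph{Proof of the $C^{p'}$-regularity conjecture}, preprint (2026), arXiv:2612.21067.

\bibitem{Sarsa}
S. Sarsa, \emph{Note on an elementary inequality and its application to the regularity of $p$-harmonic functions}, Ann. Fenn. Math. \textbf{47} (2022), 139--153.

\bibitem{Tolksdorf}
P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations \textbf{51} (1984), 126--150.

\bibitem{Ural}
N. N. Ural'tseva, \emph{Degenerate quasilinear elliptic systems}, Zap. Nauchn. Sem. Leningrad. Otdel. Mat. Inst. Steklov. \textbf{7} (1968), 184--222.
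\end{thebibliography}
\endgroup
\end{document}
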